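# Uniform Likelihood Inference for ARMA Processes with Unit Moving Average Roots

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Gaussian likelihood of an ARMA model is irregular when the moving average polynomial has zeros on or near the unit circle, and the distribution theory of its maximizer has been confined to low moving average orders. We treat ARMA$(p,q)$ models of every order, with moving average zeros of any number, location and multiplicity. The global maximizer attains the optimal local rate uniformly up to the boundary of the invertibility region, and we derive its limit law at every configuration of unit roots. The distribution of the likelihood ratio statistic is uniformly approximated by its distribution under Gaussian errors. This yields uniformly valid confidence regions.

## 1. Introduction

Moving average roots on the unit circle appear whenever a series is differenced more often than necessary. They also appear when a level or seasonal component, modeled as random, is in fact constant. ARMA models are routinely fitted to such data by maximizing the exact Gaussian likelihood. The classical theory [10] keeps the roots away from the circle and fails as they approach it: the rate changes, the limit is not normal, and estimates pile up on the boundary [2, 6]. Since the position of the roots is unknown, one needs a theory that holds on the closed invertibility region.

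The first-order case is well understood. The rate $n$ for a local maximizer was studied in [20, 21]. Davis and Dunsmuir [8] obtained the limit laws of local and global maximizers in the MA(1) model, and [7] treats the likelihood ratio test. Moderate deviations from the unit root are considered in [24].

Much less is known at higher orders. Pötscher [18] proved consistency of the exact likelihood estimator at the boundary, and [14] studies estimation with one moving average unit root and an autoregressive part. The closest work is that of Davis and Song [9]. They treat second-order moving averages with one or two unit roots and discuss extensions, working in shrinking neighborhoods of given root configurations. To our knowledge, neither the rate nor the limit law of the global maximizer is known for general $q$ and arbitrary unit roots, and no uniform result is available.

Uniform results do exist on the autoregressive side, due to Mikusheva [15] in one dimension and to Holberg and Ditlevsen [11] for vector autoregressions. Following [11], we replace the errors by Gaussian errors and invert a test with simulated quantiles. Our normalization by exact second moments and our separation of a local-to-unity component from a stationary one have analogues there.

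Three new difficulties arise for moving averages. First, the estimator has no closed form and the likelihood can be multimodal, so local expansions do not locate its maximizer. Second, the explicit diagonalization of the MA(1) covariance matrix has no counterpart at higher orders, where roots may also collide at any rate. Third, the approximating law is that of the maximum of a non-concave random field. Test inversion requires that this law has no unexpected atoms.

We make three contributions. First, we prove that the global maximizer attains the optimal rate uniformly (Theorem 3.1). The main tool is a count of generalized Toeplitz eigenvalues whose error does not depend on the roots. Second, we find the limit law for every configuration of unit roots (Theorem 3.3). Third, we prove a uniform Gaussian approximation for the likelihood ratio statistic (Theorem 3.2) and derive confidence regions from it (Theorem 4.1). We assume more moments than the MA(1) literature does, but to our knowledge the results are new for Gaussian errors as well.

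Section 2 introduces the model, Section 3 presents the asymptotic results, Section 4 deals with inference, and Section 5 concludes. The proofs are in the Appendix.

## 2. Preliminaries

*Notation.* We write $\int h=(2\pi)^{-1}\int_{-\pi}^{\pi}h(\omega)\,d\omega$, and $|E|$ for the normalized measure of a subset of the circle. The polynomials of degree at most $k$ in $\cos\omega$ form the space $\mathcal T_k$. We identify a sequence $(v_t)$ with $v(\omega)=\sum_t v_te^{it\omega}$. For real even $h$, the $n\times n$ Toeplitz matrix $T(h)$ is given by $v^*T(h)v=\int h|v|^2$, with $v$ supported on $\{1,\dots,n\}$.

The Frobenius (Hilbert–Schmidt), spectral and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. For symmetric Hilbert–Schmidt $H$ with $I+H$ positive and invertible, put
$$A(H)=(I+H)^{-1}-I,\qquad K(H)=\operatorname{tr}\{\log(I+H)+A(H)\}.$$

### 2.1. Uniform convergence

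A statement holds *uniformly* if it holds along every sequence of true parameters and error laws allowed by Assumptions M and U below. Convergence in distribution is denoted by $\to_w$.

For closed subsets of $\mathbb R^d$, $U_n\to U$ means that every point of $U$ is a limit of points $u_n\in U_n$, and that all cluster points of sequences $u_n\in U_n$ lie in $U$. Every sequence of closed sets has a convergent subsequence.

### 2.2. Model

Fix $p\ge0$ and $q\ge1$, and let $d=p+q$. Write
$$\phi(z)=1-\sum_{k=1}^p\phi_kz^k=\prod_{k=1}^p(1-w_kz),\qquad \theta(z)=1+\sum_{j=1}^q\theta_jz^j=\prod_{j=1}^q(1-z_jz),$$
where some $w_k$ or $z_j$ may vanish. The parameter $\vartheta=(\phi,\theta)$ ranges over $\Theta=\Phi\times\mathcal M$. Here $\Phi$ is a compact set of polynomials with all $|w_k|<1$, and $\mathcal M$ consists of *all* $\theta$ with $|z_j|\le1$ for every $j$. The *model densities* are $\sigma^2g_\vartheta$, where $\sigma>0$ and $g_\vartheta(\omega)=|\theta(e^{i\omega})/\phi(e^{i\omega})|^2$.

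**Assumption M.**

- **M.1.** The errors $(\epsilon_t)_{t\in\mathbb Z}$ are independent with mean 0 and variance 1. Moreover $\mathbb E|\epsilon_t|^{\kappa}\le c_\epsilon$, where $\kappa=16(2q+1)(d+1)$ and $c_\epsilon$ is a constant large enough to admit normal errors.
- **M.2.** The data $X=(X_1,\dots,X_n)^T$ come from the causal ARMA process with polynomials $\vartheta_0=(\phi_0,\theta_0)$ and innovations $\sigma_0\epsilon_t$.

Up to a constant, minus twice the profile log-likelihood is
$$\ell_n(\vartheta)=n\log\big(X^TT(g_\vartheta)^{-1}X\big)+\log\det T(g_\vartheta).$$
Let $\hat\vartheta$ be any measurable global minimizer over $\Theta$, and set
$$\hat\sigma^2(\vartheta)=\tfrac1nX^TT(g_\vartheta)^{-1}X,\qquad \hat g=\hat\sigma^2(\hat\vartheta)g_{\hat\vartheta},\qquad LR_n(\vartheta)=\ell_n(\vartheta)-\ell_n(\hat\vartheta).$$
The event $X=0$ has vanishing probability and is ignored. By scale equivariance we take $\sigma_0=1$, and we write $g_0=g_{\vartheta_0}$ and $T_0=T(g_0)$.

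## 3. Asymptotic Properties

**Assumption U.** The true value ranges over a compact set $\Theta_0\subset\Theta$ on which:

- **U.1.** $\phi_0$ is interior to $\Phi$.
- **U.2.** $w_k\ne z_j$ for all $k$ and $j$.

These are the usual identification conditions. The moving average roots may lie on the circle, be repeated, or approach the circle and each other at any rates. For $p=0$ one may take $\Theta_0=\mathcal M$.

Let $z_j$ now refer to $\theta_0$, and define
$$\rho(\omega)=\prod_{j=1}^q\big(|1-z_je^{i\omega}|^2+n^{-2}\big),\qquad d_n(g,g_0)^2=n\int\Big(\frac{g-g_0}{\rho}\Big)^2 .$$
Thus $d_n$ measures relative error, with the zeros of $g_0$ filled in at the frequency resolution $1/n$.

**Theorem 3.1 (Uniform rate).** *Under Assumptions M and U, $d_n(\hat g,g_0)=O_p(1)$ and $LR_n(\vartheta_0)=O_p(1)$ uniformly.*

This rate cannot be improved. By Lemma A.1, the Kullback–Leibler divergence between the Gaussian laws with spectral densities $g$ and $g_0$ is at most $Cd_n(g,g_0)^2$ when $d_n$ is small.

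Let $P_{n,\vartheta}(x)$ be the distribution function of $LR_n(\vartheta)$ when $\vartheta$ is the true value and the errors are Gaussian.

**Theorem 3.2 (Uniform Gaussian approximation).** *Under Assumptions M and U, for every $\eta>0$,*
$$\sup_{x\ge\eta}\big|\mathbb P(LR_n(\vartheta_0)\le x)-P_{n,\vartheta_0}(x)\big|\to0\quad\text{uniformly.}$$

We prove both theorems by first excluding distant parameters and then finding all possible limits of the local likelihood. Assumptions M and U are in force from now on.

### 3.1. Global asymptotics

Put
$$W=T_0^{-1/2}X,\qquad H[h]=T_0^{-1/2}T(h)T_0^{-1/2},\qquad Z(A)=W^TAW-\operatorname{tr}A.$$
For a model density $g$ and $H=H[g-g_0]$, minus twice the log-likelihood ratio of $g$ against $g_0$ is
$$F_n(g)=\log\det(I+H)+W^TA(H)W=K(H)+Z(A(H)).$$

**Lemma 3.1.** *For all $M$ and $\varepsilon>0$ there is an $R$ such that, uniformly for large $n$, the following has probability at least $1-\varepsilon$: $F_n(g)>M$ for every model density with $d_n(g,g_0)>R$.*

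Since $F_n(\hat g)\le0$, this proves the first claim of Theorem 3.1.

### 3.2. Mixed asymptotics

Write a model density as $g=f/a$, with $a=|\phi|^2/\int|\phi|^2$ and $f\in\mathcal T_q$. Define
$$N=fa_0-f_0a\in\mathcal T_d,\qquad L(N)=H[N/a_0^2].$$
Then $g-g_0=N/(aa_0)$, and $L(N)$ linearizes $H[g-g_0]$. Locally we therefore have a covariance model with linear structure in the sense of [1].

For each $\vartheta$, exactly one choice of $\sigma$ gives $\operatorname{tr}L(N)=0$; see Appendix A.2. Choose linear coordinates $u\in\mathbb R^d$ on this traceless subspace so that $L_n(u):=L(N)$ satisfies $\|L_n(u)\|=|u|$. Let $U_n$ be the set of coordinates of points of $\Theta$, and let $\hat u_n$ be the coordinate of $\hat\vartheta$.

In limiting expressions, $Z(A)=\sum_{i,j}A_{ij}(W_iW_j-\delta_{ij})$ with $W_i$ independent standard normal. The series converges in $L^2$ when $A$ is Hilbert–Schmidt.

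**Lemma 3.2.** *Consider any sequence of true values.*

*(a) Along a subsequence, $U_n\to U$ and, in suitable orthonormal bases, $L_n(u)$ converges in spectral norm to a Hilbert–Schmidt operator $H(u)$ on $\ell^2$ for every $u$.*

*(b) Suppose the convergences in (a) hold, and define $G\succeq0$ by $u^TGu=|u|^2-\|H(u)\|^2$. With $Y\sim\mathcal N(0,I_d)$ independent of $Z$, put*
$$F(u)=K(H(u))+Z\big(A(H(u))\big)+\tfrac12u^TGu-\sqrt2\,Y^TG^{1/2}u .$$
*Then $F$ has an almost surely unique minimizer $\hat u$ on $U$. For any sequence of error laws, $(\hat u_n,LR_n(\vartheta_0))\to_w(\hat u,-F(\hat u))$.*

*(c) The law of $-F(\hat u)$ has no atom in $(0,\infty)$.*

The operator $H(u)$ is the local-to-unity component and $G$ is the stationary one. Part (b) gives the second claim of Theorem 3.1. By (b) and (c), the two distribution functions in Theorem 3.2 have a common subsequential limit that is continuous on $[\eta,\infty)$. Pólya's argument then proves that theorem.

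### 3.3. Unit root asymptotics

Now hold $\vartheta_0$ fixed. Let $\mathcal V$ be the set of $\nu\in[0,\pi]$ with $\theta_0(e^{i\nu})=0$, and let $m_\nu$ be the multiplicity. Call $\nu$ *real* if $\nu\in\{0,\pi\}$.

Factor $\theta_0=\theta_0^u\theta_0^s$, where $\theta_0^u$ collects all $q_0$ zeros on the circle and both factors have constant term one. Then $\vartheta_0^s=(\phi_0,\theta_0^s)$ is a regular ARMA$(p,q-q_0)$ parameter. Its information matrix is $\mathcal I=\frac12\int\partial\log g_{\vartheta^s}\,(\partial\log g_{\vartheta^s})^T$, evaluated at $\vartheta_0^s$.

Let $\mathcal H_\nu$ be the completion of $C_c^\infty(0,1)$ in the norm $(\int_0^1|\chi^{(m_\nu)}|^2dt)^{1/2}$. Its elements are real-valued for real $\nu$ and complex-valued otherwise. In both cases we regard it as a real Hilbert space.

Let $\mathcal Q_\nu$ consist of the monic real polynomials of degree $2m_\nu$ that are nonnegative on $\mathbb R$, and even if $\nu$ is real. With $\hat\chi(\xi)=\int_0^1\chi(t)e^{i\xi t}dt$, define $H_Q$ and $F_\nu$ by
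$$\langle\chi,(I+H_Q)\chi\rangle=\frac1{2\pi}\int_{\mathbb R}Q(\xi)|\hat\chi(\xi)|^2d\xi,\qquad F_\nu(Q)=K(H_Q)+Z_\nu(A(H_Q)),$$
where the $Z_\nu$ are independent copies of $Z$.

**Theorem 3.3 (Limit law at arbitrary unit roots).** *Each $F_\nu$ is well defined and has an almost surely unique minimizer $\hat Q_\nu$ on $\mathcal Q_\nu$. With probability tending to one, $\hat\theta$ has exactly $m_\nu$ zeros near $e^{i\nu}$. Write them as $\exp\{i(\nu+\zeta_{\nu k}/n)\}$, and let $\hat\theta^s$ be the factor left after removing all these zeros and their conjugates. Then, jointly,*
$$\prod_{k=1}^{m_\nu}(\xi-\zeta_{\nu k})(\xi-\bar\zeta_{\nu k})\to_w\hat Q_\nu(\xi)\quad(\nu\in\mathcal V),\qquad \sqrt n(\hat\vartheta^s-\vartheta_0^s)\to_w\mathcal I^{-1/2}Y,$$
$$LR_n(\vartheta_0)\to_w|Y|^2-\sum_{\nu\in\mathcal V}F_\nu(\hat Q_\nu),$$
*where $Y\sim\mathcal N(0,I_{d-q_0})$ is independent of the $F_\nu$.*

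Every unit root is thus estimated at rate $n$, whatever its multiplicity. The $\zeta_{\nu k}$ converge to the zeros of $\hat Q_\nu$ in the closed lower half-plane, with real zeros counted at half their multiplicity. Different frequencies are asymptotically independent.

For a simple zero at 1 we have $Q=\xi^2+c^2$, and $H_Q$ has eigenvalues $c^2/(\pi k)^2$. Hence
$$-F_0(\xi^2+c^2)=\sum_{k\ge1}\Big\{\frac{c^2W_k^2}{\pi^2k^2+c^2}-\log\Big(1+\frac{c^2}{\pi^2k^2}\Big)\Big\},\tag{3.1}$$
which is the process of Davis and Dunsmuir [8].

## 4. Uniform Inference

The limit of $LR_n$ depends on the position of the roots at the scale $1/n$, which cannot be estimated consistently. We therefore invert the test, as in [3, 11, 15]. Fix $\alpha\in(0,1)$ and a small $\eta>0$. Let $c_n(\vartheta)$ be the $1-\alpha$ quantile of $P_{n,\vartheta}$, which can be simulated, and define
$$CR(\alpha)=\big\{\vartheta\in\Theta_0:LR_n(\vartheta)\le\max(c_n(\vartheta),\eta)\big\}.$$
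The floor $\eta$ accommodates pile-up at zero, in the spirit of [4].

**Theorem 4.1.** *Uniformly,*
$$\mathbb P(\vartheta_0\in CR(\alpha))-\max\{1-\alpha,\ P_{n,\vartheta_0}(\eta)\}\to0,\qquad \sup_{\vartheta\in CR(\alpha)}d_n\big(\hat\sigma^2(\vartheta)g_\vartheta,\ g_0\big)=O_p(1).$$

The region is therefore uniformly valid and of optimal size. Its coverage is asymptotically exact wherever the floor is inactive.

### 4.1. Testing for over-differencing

The hypothesis of over-differencing is $\theta(1)=0$.

**Corollary 4.1.** *Fix $\vartheta_0$ such that $\theta_0$ has a simple zero at 1. Then $\min_{\theta(1)=0}\ell_n-\min_\Theta\ell_n$ converges in distribution to the supremum of (3.1) over $c\ge0$.*

The MA(1) critical values thus apply at every order, even when other unit roots, such as seasonal ones, are present. This statement is pointwise in the remaining parameters.

## 5. Conclusion

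We obtained the rate and the limit law of the exact Gaussian likelihood estimator for ARMA models with arbitrary moving average unit roots, together with uniformly valid confidence regions. The high moment order in M.1 comes from a crude covering bound and is unlikely to be necessary. Unknown means, near cancellation of roots, and autoregressive roots approaching the circle are not covered.

## Appendix A. Proofs

Throughout, $n$ is large. The positive constants $c,C$ do not depend on $n$, the true value or the error law. We use three known facts.

- **(R)** [17] If $P$ is a trigonometric polynomial of degree at most $k$, $J$ is an arc and $E\subset J$ is measurable, then $\sup_J|P|\le(C|J|/|E|)^{2k}\sup_E|P|$. In particular, $|P|\ge c\sup_J|P|$ on at least half of $J$.
- **(W)** [23] With $m=\kappa/2$, we have $\|Z(A)\|_{L^m}\le C\|A\|$. This applies because $W=V^T\epsilon$ for an isometry $V:\mathbb R^n\to\ell^2(\mathbb Z)$.
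- **(K)** [22, Section 2.2] Suppose a process on a bounded subset of $\mathbb R^k$, $k<m$, has $L^m$ increments at most $b|u-v|$. Then it has a version that is Hölder of every order below $1-k/m$, with Hölder constant bounded in $L^m$. Its oscillation on a ball of radius $r$ has $L^m$ norm at most $Cbr$.

Put $\|N\|_n^2=n\int(N/\rho)^2$. Since $c\le a\le C$, we have $d_n(g,g_0)\asymp\|N\|_n$.

The linear map $(\delta f,\delta a)\mapsto a_0\,\delta f-f_0\,\delta a$ is a bijection from $\mathcal T_q\times\{\delta a\in\mathcal T_p:\int\delta a=0\}$ onto $\mathcal T_d$. Indeed, by U.2 the polynomials $a_0$ and $f_0$ in $\cos\omega$ are coprime and at least one has full degree. An element of the kernel is therefore proportional to $(f_0,a_0)$, hence zero, and the dimensions agree. By compactness of $\Theta_0$ and $\rho\le C$,
$$\|f-f'\|_\infty+\|a-a'\|_\infty\le C\|N-N'\|_\infty\le Cn^{-1/2}\|N-N'\|_n.\tag{A.1}$$

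Comparing factors gives $\rho\ge\max(n^{-2q},|\theta_0|^2)$ and
$$\rho(\omega')\le C(1+n|\omega-\omega'|)^{2q}\rho(\omega),\qquad n\int\Big(1-\frac{|\theta_0|^2}{\rho}\Big)\le C.\tag{A.2}$$
For the last bound, the integrand is at most $\sum_j(1+n^2|1-z_je^{i\omega}|^2)^{-1}$. Applying (R) on an arc of length $1/n$ also gives $\sup|N|/\rho\le C\|N\|_n$.

We begin with three auxiliary results. Part (a) of the first is an elementary case of the weighted inequalities in [13].

**Lemma A.1.** *The following hold with any point of $\Theta$ in the role of $\vartheta_0$.*

*(a) $cT(\rho)\preceq T_0\preceq CT(\rho)$, and $\rho(\omega)|v(\omega)|^2\le(n+q)\int\rho|v|^2$ for $v\in\mathbb C^n$.*

*(b) $\|H[h]\|_2\le C\sup|h|/\rho$, $\ \|H[h]\|^2\le Cn\int(h/\rho)^2$, and $\|H[h]\|_1\le Cn\int|h|/\rho$.*

*Proof.* Let $v$ have at most $n+q$ consecutive nonzero coefficients, and let $x=(1-ze^{i\omega})v$ with $|z|\le1$. Then $v_t=\sum_{s\le t}z^{t-s}x_s$, so $\int|v|^2\le(n+q)^2\int|x|^2$. Expand the product defining $\rho$ and use this inequality to restore the missing factors one at a time. This gives $T(\rho)\preceq CT(|\theta_0|^2)$. The reverse bound is clear, and $g_0\asymp|\theta_0|^2$.

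By the Fejér–Riesz theorem, $\rho=|b|^2$ with $\deg b\le q$. Cauchy–Schwarz applied to the coefficients of $bv$ gives the pointwise bound.

For (b), part (a) allows us to replace $T_0$ by $T(\rho)$. The spectral bound is then immediate. If $(v_k)$ is an orthonormal basis of $\mathbb C^n$ in $L^2(\rho)$, the pointwise bound gives $\rho\sum_k|v_k|^2\le n+q$. By Bessel's inequality,
$$\sum_{k,l}\Big|\int hv_k\bar v_l\Big|^2\le\sum_k\int(h/\rho)^2\rho|v_k|^2\le(n+q)\int(h/\rho)^2.$$
The trace bound follows by treating the positive and negative parts of $h$ separately. ∎

**Lemma A.2.** *Let $N\in\mathcal T_d$, let $a\in\mathcal T_p$ be positive, and put $H=H[N/(aa_0)]$ and $y=N/(af_0)$. For each real $x$, the number of eigenvalues of $H$ above $x$ is within $C$ of $n|\{y>x\}|$. The same holds for eigenvalues below $x$ and the set $\{y<x\}$.*

*Proof.* The first number is the positive index of $T(P/(aa_0))$, where $P=N-xf_0a\in\mathcal T_d$. Write $aa_0=|b|^2$ with $\deg b\le2p$. On the vectors $v=bv'$, a subspace of codimension $2p$, the form is the Toeplitz form of $P$ of order $n-2p$.

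That matrix is a principal submatrix of the circulant of order $n-2p+d$ whose eigenvalues are the values of $P$ at the Fourier frequencies. Either $P=0$ or $P$ has at most $2d$ zeros, so $n|\{P>0\}|+O(1)$ of these values are positive. Interlacing gives the claim. Negative values are counted in the same way. ∎

For a symmetric $H$ with eigenvalues $h_k$, put $D(H)=\sum_k\min(h_k^2,1)$.

**Lemma A.3.** *Let $H$ be as in Lemma A.2 with $c\le a\le C$, and write $D=D(H)$. Constants may depend on a given $C_0$.*

*(a) If $\|N\|_\infty\le C_0$, then $\|N\|_n\le C(1+D)^{2q+1}$.*

*(b) If $H=H[g-g_0]$ for a model density with $C_0^{-1}\le\sigma^2\le C_0$, then the eigenvalues $\lambda_k$ of $I+H$ satisfy*
$$\lambda_{\min}\ge c(1+D)^{-2q},\qquad \#\{k:\lambda_k<\delta\}\le C\delta^{1/(2q)}(1+D)+C\quad(0<\delta\le\delta_0).$$

*Proof.* Integrating Lemma A.2 against $2x\,dx$ on $(0,1)$ gives
$$n\int\min(y^2,1)\le D+C.\tag{A.3}$$
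Since $|y|\ge c|N|/\rho$, we get $n\int\min((N/\rho)^2,1)\le C(1+D)$.

Let $S=\sup|N|/\rho\le C_0n^{2q}$, and suppose $S\ge1$. Take an arc of length $c_1S^{1/(2q)}/n\le1$ centered at a point where the supremum is attained. By (R) and (A.2), $|N|/\rho\ge c$ on half of this arc. Hence $S\le C(1+D)^{2q}$. Now $\|N\|_n^2\le C\max(1,S^2)(1+D)$, which proves (a).

For (b), put $r=g/g_0=1+y$. We have $\min((1/r-1)^2,1)\le4\min(y^2,1)$. The preceding argument therefore applies with $g$ and $g_0$ interchanged, and with $\rho$ built from the moving average polynomial of $g$. Lemma A.1(b) then gives $1/\lambda_{\min}\le C(1+D)^{2q}$.

The set $E=\{r<\delta\}$ is a union of boundedly many arcs, so it contains an arc $J$ with $|J|\ge c|E|$. On $J$ we have $f\le C\delta f_0$. By (R), every arc $J'\supset J$ satisfies
$$\sup_{J'}f\le C\delta\,(|J'|/|J|)^{2q}\sup_{J'}f_0.$$
Taking for $J'$ the whole circle, where $\sup f\ge c$, shows that $|J|\le C\delta^{1/(2q)}$.

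For small $c_2$ and $\delta\le\delta_0$, we may therefore take $|J'|=c_2\delta^{-1/(2q)}|J|$. On half of $J'$ we have $f_0\ge c\sup_{J'}f_0$, and there $r\le Cc_2^{2q}<1/2$. Thus $|E|\le C\delta^{1/(2q)}|\{r<1/2\}|$. Now use (A.3) and Lemma A.2. ∎

Apply Lemma A.3(a) with $a=a_0$ and with $\|N\|_n$ equal to a large constant. Then $\|L(N)\|^2\ge D(L(N))\ge1$. Homogeneity and Lemma A.1 give
$$\|L(N)\|\asymp\|N\|_n.\tag{A.4}$$

### A.1. Global asymptotics

*Proof of Lemma 3.1.* We use a peeling argument in the manner of [12].

*Step 1: the scale.* By (W), the bounds $|X|^2\ge n/2$ and $|W|^2\le2n$ hold with probability tending to one. Prediction from a finite past has error variance at least $\sigma^2$, so $\log\det T(g)\ge n\log\sigma^2$. Also $T(g)\preceq C\sigma^2I$ and $\log\det T_0\le Cn$. Hence
$$F_n(g)\ge n(\log\sigma^2+c\sigma^{-2}-C).$$
This exceeds $n$ unless $C_0^{-1}\le\sigma^2\le C_0$ for a fixed $C_0$. We restrict attention to that range.

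*Step 2: the mean.* For $s\in[3/4,1)$ put $A_s(H)=-H(I+sH)^{-1}$. Since $1/\lambda-1\ge(1-\lambda)/(1-s+s\lambda)$ for $\lambda>0$,
$$F_n(g)\ge\sum_k\psi_s(\lambda_k)+Z(A_s(H)),\qquad \psi_s(\lambda)=\log\lambda+\frac{1-\lambda}{1-s+s\lambda}.$$
The function $\psi_s$ increases with $s$, and $\psi_s(1)=0$. With $\delta=(1-s)^2/s^2$,
$$\psi_s'(\lambda)=\frac{s^2(\lambda-1)(\lambda-\delta)}{\lambda(1-s+s\lambda)^2}.$$
Comparison with $\psi_{3/4}$ on $[1/9,\infty)$, and monotonicity on $[\delta,1/9]$, give $\psi_s(\lambda)\ge c_0\min((\lambda-1)^2,1)$ for all $\lambda\ge\delta$. The constant $c_0$ is absolute. For $\lambda<\delta$ we use $\psi_s(\lambda)\ge\log\lambda$.

By Lemma A.3(b),
$$\sum_{\lambda_k<\delta}\Big(c_0+\log\frac1{\lambda_k}\Big)=\Big(c_0+\log\frac1\delta\Big)\#\{\lambda_k<\delta\}+\int_0^{\delta}\#\{\lambda_k<x\}\frac{dx}x$$
$$\le C\delta^{1/(2q)}\log(1/\delta)\,(1+D)+C\log(1/\delta)+C\log(2+D).$$
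Here we used that the integrand vanishes for $x\le\lambda_{\min}$. Fixing $s$ close enough to one, we obtain
$$\sum_k\psi_s(\lambda_k)\ge c_0D/2-C.\tag{A.5}$$

*Step 3: the fluctuation.* Since $I+sH\succeq(1-s)I$, we have $\|A_s(H)\|^2\le CD$ and $\|A_s(H)-A_s(H')\|\le C\|H-H'\|$.

By Lemma A.3(a), the numerators $N$ with $D\le k$ lie in a $\|\cdot\|_n$-ball of radius $Ck^{2q+1}$. On this set, (A.1) and Lemma A.1 give $\|H-H'\|\le Ck^{2q+1}\|N-N'\|_n$. Cover it by $Ck^{(4q+2)(d+1)}$ balls of radius $k^{-(2q+1)}$. By (W) and (K),
$$\Big\|\sup_{D\le k}|Z(A_s(H))|\Big\|_{L^m}\le Ck^{1/2+(4q+2)(d+1)/m}=Ck^{3/4}.$$

The supremum thus exceeds $c_0k/8$ with probability at most $Ck^{-1/4}$. Sum this over dyadic $k\ge k_0$ and use (A.5). With probability at least $1-Ck_0^{-1/4}$, we get $F_n(g)\ge c_0D/4-C$ whenever $D\ge k_0$. By Lemma A.3(a), a large $d_n$ forces a large $D$. ∎

### A.2. Mixed asymptotics

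*Proof of Lemma 3.2.*

*Step 1: reduction to a linear model.* The density $\tau g$ has numerator $N_\tau=\tau fa_0-f_0a=\tau N+(\tau-1)f_0a$. Both $\operatorname{tr}L(fa_0)$ and $\operatorname{tr}L(f_0a)$ are positive, so exactly one $\tau>0$ makes $L(N_\tau)$ traceless.

If $\|N\|_n\le R$, then $|\operatorname{tr}L(N)|\le CR\sqrt n$, while $\operatorname{tr}L(f_0a)\ge cn$ and $\|f_0a\|_n\le C\sqrt n$. Hence $\tau-1=O(R/\sqrt n)$ and $\|N_\tau\|_n\le CR$.

Put $\Lambda_n(u)=\ell_n(\vartheta)-\ell_n(\vartheta_0)$, which is at least $\min_\sigma F_n(\sigma^2g_\vartheta)$. Lemma 3.1 and (A.4) show that
$$\lim_{R\to\infty}\liminf_{n\to\infty}\mathbb P\big(\Lambda_n(u)>1\text{ for all }u\in U_n\text{ with }|u|>R\big)=1.\tag{A.6}$$

Now let $u\in U_n$ with $|u|\le R$, and let $H=H[g-g_0]$ for the traceless choice of scale. By (A.1) and Lemma A.1, $\|H-L_n(u)\|=O(n^{-1/2})$. By Lemma A.3(b), $I+H\succeq c_RI$. It follows that $\operatorname{tr}H$ and $\operatorname{tr}A(H)$ are $O(1)$.

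Both $K$ and $A$ are Lipschitz in Frobenius norm on bounded sets where $I+H\succeq c_RI/2$. By (W) and (K), the processes $Z(A(H))$ and $Z(A(L_n(u)))$ are therefore bounded in probability and stochastically equicontinuous. Since $|W|^2/n\to_p1$,
$$\Lambda_n(u)=n\log\Big(1+\frac{W^TA(H)W}{|W|^2}\Big)+\log\det(I+H)=K(L_n(u))+Z\big(A(L_n(u))\big)+o_p(1),\tag{A.7}$$
uniformly over these $u$.

*Step 2: separating the components.* Work in an eigenbasis of $\Sigma_n=\sum_{k=1}^dL_n(e_k)^2$, with eigenvalues in decreasing order, and embed $\mathbb R^n$ in $\ell^2$. Let $\Pi_j$ project onto the first $j$ coordinates. We have $\operatorname{tr}\Sigma_n=d$ and $L_n(u)^2\preceq|u|^2\Sigma_n$, so
$$\|L_n(u)(I-\Pi_j)\|_2^2\le d|u|^2/j.$$
A subsequence along which all matrix entries and the sets $U_n$ converge therefore satisfies (a).

Now assume (a). The remainder $R_n=L_n(u)-H(u)$ tends to zero in spectral norm and is bounded in Frobenius norm. Hence $\|R_n\|^2\to u^TGu$. For $u\in U$, the resolvent identity gives
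$$\|A(L_n(u))-A(H(u))+R_n\|\to0,$$
because each remaining term has a factor $H(u)R_n$, $R_nH(u)$ or $R_n^2$. Each eigenvalue $h$ contributes $h^2/2+O(|h|^3)$ to $K$, so
$$K(L_n(u))\to K(H(u))+\tfrac12u^TGu.$$

Suppose the errors are Gaussian. Then $W$ is standard normal in every orthonormal basis. By Lindeberg's theorem, $Z(R_n)\to_w\mathcal N(0,2u^TGu)$, jointly in $u$ by linearity. The limit is independent of $(W_i)$, since deleting finitely many rows and columns changes $R_n$ by $o(1)$ in Frobenius norm.

The finite-dimensional laws of the right side of (A.7) thus converge to those of $F$. By Lemma B.2 the same is true for all error laws. Equicontinuity and $U_n\to U$ make the convergence locally uniform, and (A.6) passes to $F$. In particular, $F$ attains its minimum on $U$. Part (b) follows from the argmin theorem once uniqueness is proved.

*Step 3: infinite rank.* If $u\ne0$ and $Gu=0$, then $H(u)$ has infinite rank. Indeed, in this case $L_n(u)\to H(u)$ in Frobenius norm. If the rank were $k<\infty$, then $\lim_nD(L_n(tu))\le k$ for every $t$. For large $t$ this contradicts Lemma A.3(a) and (A.4).

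Put $S_i(u)=\sum_jA(H(u))_{ij}W_j$. We claim that, almost surely, there are no distinct $u,v\in U$ with
$$G(u-v)=0\qquad\text{and}\qquad S_i(u)=S_i(v)\ \text{ for all }i.\tag{A.8}$$
For distinct $u,v$ with $G(u-v)=0$, the operator
$$A(H(u))-A(H(v))=-(I+H(u))^{-1}H(u-v)(I+H(v))^{-1}$$
has infinite rank. Choose $2d+1$ linearly independent rows. The corresponding Gaussian vector $(S_i(u)-S_i(v))_i$ has a bounded density, uniformly on a neighborhood of $(u,v)$. By (K) it is Hölder of some order $\beta>2d/(2d+1)$.

Cover the neighborhood by $O(\varepsilon^{-2d})$ cells of diameter $\varepsilon$. The probability that the vector vanishes somewhere, while its Hölder constant is at most $b$, is $O(\varepsilon^{-2d}(b\varepsilon^\beta)^{2d+1})$. This tends to zero with $\varepsilon$. Countably many neighborhoods cover all pairs, which proves the claim.

*Step 4: uniqueness and atoms.* The argument is related to that of [5]. It suffices to consider the minimum $F_*$ of $F$ over $U\cap\{|u|\le R\}$.

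As a function of one variable $W_i$ or $Y_k$, $F_*$ is a minimum of quadratics with bounded coefficients. It is therefore semiconcave, and differentiable almost everywhere. By Fubini's theorem, all these partial derivatives exist almost surely. At every minimizer $u$ they equal $2S_i(u)$ and $-\sqrt2(G^{1/2}u)_k$. Two distinct minimizers would thus satisfy (A.8), so the minimizer is unique.

The derivative of a function of one variable vanishes at almost every point of a level set where it exists. On the event $\{F_*=x\}$, all the partial derivatives therefore vanish almost surely. The claim with $v=0$ forces the minimizer to be $0$, so $x=0$. This proves (c). ∎

### A.3. Unit root asymptotics

*Proof of Theorem 3.3.* We identify the objects in Lemma 3.2.

*Step 1: coordinates.* For real $\nu$, put $t_\nu=2n^2(1-\cos(\omega-\nu))$ and $\mu_\nu=m_\nu$. Otherwise put $t_\nu=n(\cos\nu-\cos\omega)/\sin\nu$ and $\mu_\nu=2m_\nu$. At $\omega=\nu+\xi/n$, the function $t_\nu$ tends to $\xi^2$ or $\xi$, respectively.

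Partial fractions in $\cos\omega$ give a unique representation
$$\frac N{f_0a_0}=\sum_{\nu\in\mathcal V}\sum_{j=1}^{\mu_\nu}c_{\nu j}t_\nu^{-j}+\frac{w}{\sqrt n},\qquad w\in\mathcal W=\frac{\mathcal T_{d-q_0}}{|\theta_0^s|^2a_0}.\tag{A.9}$$
Let $Q_\nu(\xi)=\xi^{2m_\nu}(1+\sum_jc_{\nu j}t^{-j})$, with $t=\xi^2$ for real $\nu$ and $t=\xi$ otherwise.

The contribution of $w$ to $L(N)$ is $n^{-1/2}H[g_0w]$, which has spectral norm $O(n^{-1/2})$. By (B.1) below and Parseval's identity, its squared Frobenius norm tends to $\int w^2$, and its trace is $\sqrt n\int w+o(1)$.

The double sum contributes $H[h]$, where $|h|/\rho\le C(1+n\operatorname{dist}(\omega,\pm\mathcal V))^{-1}$. By Lemma A.1 its trace is $O(\log n)$. Let $h^b$ be the restriction of $h$ to frequencies within $b/n$ of $\pm\mathcal V$. The same lemma gives
$$\|H[h-h^b]\|\le Cb^{-1/2},\qquad \|H[h^b]\|_1\le C\log(2+b).\tag{A.10}$$

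*Step 2: the limit operator.* We show that $H[h]\to H:=\bigoplus_\nu H_{Q_\nu}$ in Frobenius norm, in bases that do not depend on the $c_{\nu j}$.

Let $g_0(\omega)\sim\gamma_\nu(\omega-\nu)^{2m_\nu}$ near $\nu$. For $v\in\mathbb R^n$ with $\int g_0|v|^2\le1$, set
$$V_\nu(\xi)=\gamma_\nu^{1/2}n^{-m_\nu-1/2}\,v(\nu+\xi/n).$$
By Lemma A.1(a), $V_\nu$ is $O(n^q)$ on $\mathbb R$. On $|\xi|\le cn$ it is bounded, and has bounded norm in $L^2((1+\xi^2)^{m_\nu}d\xi)$.

The frequencies of $V_\nu$ lie in $[0,1]$. It is therefore reproduced by convolution with a fixed Schwartz function, which gives local equicontinuity. It is also orthogonal to the Fourier transform of every test function supported outside $[0,1]$. Along a subsequence, $V_\nu$ thus converges locally uniformly to $\hat\chi_\nu$, where $\chi_\nu$ lies in the Sobolev space $H^{m_\nu}(\mathbb R)$ and vanishes outside $[0,1]$. That is, $\chi_\nu\in\mathcal H_\nu$.

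Conversely, let $\chi\in\mathcal H_\nu$ be a test function. Define
$$(E_n\chi)_t=\gamma_\nu^{-1/2}n^{m_\nu-1/2}\chi(t/n)e^{-i\nu t}$$
for real $\nu$, and take $\sqrt2$ times the real part otherwise. Extend $E_n$ linearly to sums over $\nu$. By Poisson summation, the rescaled transform of $E_n\chi$ near $\nu$ converges to $\hat\chi$, or to $\hat\chi/\sqrt2$ for non-real $\nu$. It decays faster than any power of $n\operatorname{dist}(\omega,\pm\nu)$. Dominated convergence gives
$$\int g_0\,E_n\chi\,\overline{E_n\chi'}\to\langle\chi,\chi'\rangle,\qquad \int h\,E_n\chi\,\overline{E_n\chi'}\to\langle\chi,H\chi'\rangle.$$

Suppose $v_n$ is bounded in $L^2(g_0)$ and asymptotically orthogonal to every $E_n\chi$. Then all its limits $\chi_\nu$ vanish, so $\int|h^b||v_n|^2\to0$ for each $b$. Since $|h-h^b|\le C\rho/b$, we obtain $H[h]T_0^{1/2}v_n\to0$.

Take an orthonormal basis $(\chi_i)$ of $\bigoplus_\nu\mathcal H_\nu$ consisting of test functions. Orthonormalize a slowly growing number of the vectors $T_0^{1/2}E_n\chi_i$, and complete them to a basis of $\mathbb R^n$. In this basis the entries of $H[h]$ converge to those of $H$. The preceding paragraph gives $\lim_j\limsup_n\|H[h](I-\Pi_j)\|_2=0$. Thus $H[h]\to H$ in spectral norm, and (A.10) upgrades this to Frobenius norm.

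Consequently,
$$\|L(N)\|^2\to\sum_\nu\|H_{Q_\nu}\|^2+\int w^2,$$
which is a positive definite form in $(c,w)$. On bounded sets, tracelessness fixes the constant part of $w$ and forces $\int w\to0$. We may therefore use $(c,w-\int w)$ in place of $u$. In these coordinates $H(u)=\bigoplus_\nu H_{Q_\nu}$ and $u^TGu=\int w^2$.

*Step 3: the constraint set.* Let $(c,w)$ converge. The numerator $N$ determines $(f,a)$ through the linear bijection above. We have $a=a_0+O(n^{-1/2})$ and $f/f_0=N/(f_0a_0)+a/a_0$. Hence
$$\frac{n^{2m_\nu}f(\nu+\xi/n)}{\gamma_\nu a_0(\nu)}\to Q_\nu(\xi)\quad\text{locally uniformly in }\xi\in\mathbb C.\tag{A.11}$$
If $f\ge0$, each limit $Q_\nu$ therefore belongs to $\mathcal Q_\nu$.

Conversely, suppose every $Q_\nu$ is strictly positive. Then $f>0$ within $b/n$ of $\pm\mathcal V$, by (A.11). Elsewhere $f/f_0\ge1-C/b-o(1)$. By U.1 and spectral factorization, $f/a$ is a model density for large $n$. Strictly positive polynomials are dense in $\mathcal Q_\nu$, so
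$$U=\prod_\nu\mathcal Q_\nu\times\Big\{w\in\mathcal W:\int w=0\Big\}.$$

*Step 4: the estimator.* Along feasible sequences as in Step 3, $\vartheta\to\vartheta_0$ by (A.1) and uniqueness of the factorization. The zeros of $f$ near $\nu$ are $\nu+\zeta_{\nu k}/n$ and their conjugates. By (A.11) and Hurwitz's theorem, $\prod_k(\xi-\zeta_{\nu k})(\xi-\bar\zeta_{\nu k})\to Q_\nu$.

On a closed arc free of unit roots, $|\theta^u/\theta_0^u|^2=1+O(1/n)$. There (A.9) gives
$$\log\big(\sigma^2g_{\vartheta^s}/g_{\vartheta_0^s}\big)=w/\sqrt n+O(1/n).$$
The components of $\partial\log g_{\vartheta^s}$ have mean zero. Together with the constant function they form a basis of $\mathcal W$, by U.2, and by analyticity they remain independent on the arc. Taylor's formula gives $\sqrt n(\vartheta^s-\vartheta_0^s)\to x$, where $w=x^T\partial\log g_{\vartheta^s}$. In particular, $\int w^2=2x^T\mathcal Ix$.

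The limit process of Lemma 3.2 is therefore
$$\sum_\nu F_\nu(Q_\nu)+x^T\mathcal Ix-2Y^T\mathcal I^{1/2}x$$
on a product set, and it is the same along all subsequences. Minimizing each term separately proves the theorem. ∎

## Appendix B. Gaussian Approximation

Let $\psi(\omega)=\theta_0(e^{-i\omega})/\phi_0(e^{-i\omega})$. Then $v^TX=\langle\psi v,\epsilon\rangle$, and the isometry in (W) is $Vx=\psi\,T_0^{-1/2}x$. Let $\Pi_V$ be the projection onto its range, and let $\Pi$ be the projection onto the coordinates $1,\dots,n$ of $\ell^2(\mathbb Z)$.

Both ranges have dimension $n$. Both contain $\theta_0(e^{-i\omega})v$ for every $v$ supported on $\{d+1,\dots,n\}$. Hence $\Pi_V-\Pi$ has rank at most $2d$. If $M_y$ denotes multiplication by a bounded even function $y$, it follows that
$$VH[g_0y]V^T=\Pi_VM_y\Pi_V,\qquad \|\Pi_VM_y\Pi_V-\Pi M_y\Pi\|_1\le C\|y\|_\infty.\tag{B.1}$$

**Lemma B.1.** *Let $u$ be bounded and $B=VL_n(u)V^T$. Then $\sup_t|Be_t|\to0$ and $\sum_tB_{tt}^2\to0$ uniformly.*

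*Proof.* Put $h=N/a_0^2$. Let $x=\psi v$ be a unit eigenvector of $B$ with eigenvalue $\mu$, where $|\mu|\ge\delta$. For $1\le t\le n$,
$$|\mu\langle x,\psi e_t\rangle|=\Big|\int hv\,e^{-it\omega}\Big|\le\Big(\int h^2/\rho\Big)^{1/2}\Big(\int\rho|v|^2\Big)^{1/2}=O(n^{-1/2}).\tag{B.2}$$
We claim that $\sup_t|x_t|\to0$. Suppose instead that $|x_{t_n}|\ge c$.

Pass to a subsequence along which the roots converge. Factor $\psi=\psi^u\psi^s$, where $\psi^u$ contains the $k$ moving average factors whose roots tend to the circle. Both $\psi^s$ and $1/\psi^s$ converge uniformly. The sequence $x/\psi^s=\psi^uv$ is thus bounded in $\ell^2$, and it is supported on $[1-k,n]$.

Shift time by $t_n$ and take weak limits, marked by a star. We obtain $x_*=\psi_*^sx_*'\ne0$. The shifted sample interval converges to a set $J$, which is $\mathbb Z$, a half-line, or empty, and $x_*'$ is supported on $J+[-k,0]$.

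The vectors $\psi_*^ue_t$, $t\in J$, span a dense subspace of $\ell^2(J+[-k,0])$. Indeed, a vector orthogonal to all of them solves a recursion whose characteristic roots have modulus one, and such a solution is square summable only if it vanishes. Hence $x_*$ lies in the closed span of $\{\psi_*e_t:t\in J\}$. By (B.2) it is also orthogonal to that span. This contradiction proves the claim.

Expanding in eigenvectors gives $|Be_t|^2\le\delta^2+o(1)\|B\|^2$ for every $\delta>0$. The first assertion follows.

For the second, put $y=h|\phi_0|^2/\rho$, which is bounded. Then $h-g_0y=h(1-|\theta_0|^2/\rho)$. Lemma A.1, (A.2) and (B.1) give $\|B-\Pi M_y\Pi\|_1\le C$.

The diagonal of $\Pi M_y\Pi$ equals $\int y$ on $\{1,\dots,n\}$ and vanishes elsewhere. Since $\operatorname{tr}B=0$, we get $n|\int y|\le C$, and so $\sum_t|B_{tt}|\le C$. Combining this with $\sup_t|B_{tt}|\to0$ completes the proof. ∎

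**Lemma B.2.** *Let $u_1,\dots,u_k$ be fixed, with $I+L_n(u_i)\succeq cI$. The vector $(Z(A(L_n(u_i))))_{i\le k}$ has the same limits in distribution as it has under Gaussian errors.*

*Proof.* For $L=L_n(u_i)$, put $\tilde A=VA(L)V^T$. We have
$$A(L)=-(I+L)^{-1}L=-L+L(I+L)^{-1}L.$$
Hence $|\tilde Ae_t|\le C|Be_t|$ and $|\tilde A_{tt}+B_{tt}|\le C|Be_t|^2$. Since $\sum_t|Be_t|^2$ is bounded, Lemma B.1 gives $\sup_t|\tilde Ae_t|\to0$ and $\sum_t\tilde A_{tt}^2\to0$. Therefore
$$Z(A(L))=\sum_{s\ne t}\tilde A_{st}\epsilon_s\epsilon_t+o_p(1).$$

We now use the invariance principle of [16, 19]. It concerns multilinear forms of bounded degree and bounded variance in independent standardized variables with bounded third absolute moments. If the largest influence tends to zero, replacing the variables by standard normals changes the characteristic function by $o(1)$.

Here the influence of $\epsilon_t$ is at most $4|\tilde Ae_t|^2$. Infinite sums are covered by $L^2$ approximation. Applying the principle to linear combinations over $i$ proves the lemma. ∎

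## Appendix C. Confidence Regions

*Proof of Theorem 4.1.* By Theorem 3.2, the coverage probability is $P_{n,\vartheta_0}(\max(c_n(\vartheta_0),\eta))+o(1)$. By Lemma 3.2(c), the largest jump of $P_{n,\vartheta_0}$ on $[\eta,\infty)$ tends to zero uniformly. This gives the first claim.

Theorem 3.1, applied to Gaussian errors, shows that the critical values are bounded on $\Theta_0$ by a constant $M$ for large $n$. Every $\vartheta\in CR(\alpha)$ then satisfies
$$F_n(\hat\sigma^2(\vartheta)g_\vartheta)\le\ell_n(\vartheta)-\ell_n(\vartheta_0)\le LR_n(\vartheta)\le M.$$
Lemma 3.1 gives the second claim. ∎

*Proof of Corollary 4.1.* In the coordinates (A.9), the constraint $\theta(1)=0$ is $N(0)=0$, that is, $c_{0,1}=0$. Under this constraint $f/f_0=1+o(1)$ within $b/n$ of zero. Step 3 of Appendix A.3 then shows that the restricted sets converge to $U$ with $\mathcal Q_0$ replaced by $\{\xi^2\}$.

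The restricted and unrestricted minima are taken over the same process, so they converge jointly by (A.6) and (A.7). All terms except $F_0$ cancel in their difference, which leaves $-\min_{\mathcal Q_0}F_0$. ∎
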